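\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\prf}{{\em Proof}. }
\newcommand{\qed}{\hspace*{\fill}$\Box$}
\newcommand{\ko}{{\mathcal O}}
\newcommand{\IA}{{\mathbb A}}
\newcommand{\IC}{{\mathbb C}}
\newcommand{\gm}{{\mathfrak m}}
\newcommand{\gl}{{\mathfrak g}}
\newcommand{\Hilb}{{\rm Hilb}}
\newcommand{\Quot}{{\rm Quot}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Stab}{{\rm Stab}}
\newcommand{\id}{{\rm id}}

\begin{document}
\title{Elementary Components of the Quotient Scheme of a Threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

We work over $\IC$. For a smooth projective variety $X$ and a vector bundle $E$
of rank $r\geq1$ on $X$, write $\Quot(E,\ell)$ for the scheme of
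zero-dimensional quotients of $E$ of length $\ell$. If $X$ is a surface, this
scheme and all fibres of its support morphism are irreducible \cite{EL}.
If $X$ is a threefold, it is reducible for $\ell\geq78$
\cite{Iarrobino72},\cite{Iarrobino84}. This is shown by a parameter count, which
does not tell what the additional components are. Every component is built from
{\em elementary} ones, i.e.\ from components whose members are all supported at
a single point. The aim of this paper is to exhibit such components:

\begin{theorem}\label{main}--- Let $X$ be a threefold. For every integer
$k\geq3$ there is a constant $C_k>0$ with the following property. If $a$ and
$\lambda$ are integers with $C_k\leq\lambda\leq k(a+1)-C_k$, and if
$$\ell=ka(a+1)+\frac{k^3-k}{3}+2\lambda,$$
then $\Quot(E,\ell)$ has an elementary, generically non-reduced component of
dimension
$$(k+r)\ell-\frac{k(k+1)^2(k+2)}{3}+3.$$
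Its general point is a surjection $E\to\ko_{X,p}/I$, where $I$ is one of the
ideals
$$(f)+\gm^{d+2}\subset I\subset(f)+\gm^{d},\qquad{\rm ord}(f)=2k,\quad d=a+k-1,$$
described in Section \ref{ideals}. One may take $C_3=10^6$.
\end{theorem}

\begin{corollary}\label{many}--- On a threefold, the number of elementary
components of $\Quot(E,\ell)$ tends to infinity as $\ell$ runs through the even
integers.
\end{corollary}

For $r=1$ the theorem solves Problem VII in Jelisiejew's list \cite{Problems},
which asks for a description of any component of $\Hilb^\ell(\IA^3)$ other than
the smoothable one. It also answers Problem I, on non-reducedness. See
\cite{Sivic} for a recent account of both. In dimension at least four,
components can be recognised from their tangent spaces
\cite{IE},\cite{Elementary}. Here the tangent spaces are too large for that.

The ideals $I$ are analogues, on a singular surface, of the 2-step ideals of
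Giovenzana, Giovenzana, Graffeo and Lella \cite{GGGL}. The values $k=3$, $a=4$,
$\lambda=5$ give Iarrobino's family of length 78 and dimension 235
\cite{Iarrobino84}. They lie far outside the range of the theorem, and we do not
decide whether that family is a component.

The proof reduces the problem to quotient schemes of {\em surfaces}. We
degenerate $\IA^3$ to $Q\times\IA^1$, where $Q$ is the quadric cone, and regard
an ideal as a quotient of $\ko_Q^k$ with an endomorphism. At smooth points of
$Q$ such quotients are controlled by their socles, as in Ellingsrud and Lehn
\cite{EL}. At the vertex we pass to the McKay quiver, as Craw, Gammelgaard,
Gyenge and Szendr\H{o}i do in \cite{CGGS}, and use Lusztig's dimension formula
\cite{Lusztig}.

\section{The Ideals}\label{ideals}

Let $P=\IC[x,y,z]$ and $\gm=(x,y,z)$. Throughout, $k,a,\lambda,d,\ell$ are as in
the theorem, and
$$\kappa=ka,\qquad\mu=\kappa+k-\lambda,\qquad\gamma=\frac{k(k+1)^2(k+2)}{3}-4.$$
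The hypothesis of the theorem reads $\lambda,\mu\geq C_k$. The constant $C_k$
will be fixed in Section \ref{special}. It will ensure that $d\geq2k$ and
$\kappa\geq10k$.

Let $A$ be a graded $P$-algebra with the Hilbert function of a plane curve of
degree $2k$. Then $A_{d-1}$, $A_d$, $A_{d+1}$ have dimension $2\kappa-k$,
$2\kappa+k$, $2\kappa+3k$, respectively, and
$\sum_{j<d}\dim A_j=\ell-\kappa-2\lambda$. A {\em regular pair} in $A$ consists
of a subspace $W\subset A_d$ of dimension $\mu$ and a subspace
$V\subset A_{d+1}$ of codimension $\lambda$ such that $P_1W\subset V$ and such
that the following multiplication map is injective:
$$P_1\otimes V^\perp\to A_d^*\quad\mbox{if }2\lambda\leq\kappa,\qquad\quad
P_1\otimes W\to A_{d+1}\quad\mbox{if }2\lambda>\kappa.$$
In the first case $V$ varies in an open subset of a Grassmannian, and $W$ is any
$\mu$-dimensional subspace of $(P_1V^\perp)^\perp$. In the second case the roles
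of $W$ and $V^\perp$ are exchanged. There is room for the second choice, since
\begin{equation}\label{room}
\mu\leq\dim A_d-3\lambda\ \mbox{ if }2\lambda\leq\kappa,\qquad
\lambda\leq\dim A_{d+1}-3\mu\ \mbox{ if }2\lambda>\kappa.
\end{equation}
Hence, if $A$ varies in a flat family, the regular pairs form a scheme which is
smooth over the base. Its non-empty fibres are irreducible of dimension
$\mu(\kappa+\lambda)+\lambda(2\kappa+3k-\lambda)-3\lambda\mu$.

Now let $f\in\gm^{2k}/\gm^{d+2}$ have leading form $f_{2k}\neq0$, and let
$A=P/(f_{2k})$. There is an exact sequence
$$0\longrightarrow A_{d+1}\longrightarrow
\frac{(f)+\gm^d}{(f)+\gm^{d+2}}\longrightarrow A_d\longrightarrow0.$$
Given a regular pair $(W,V)$, consider the subspaces of the middle term which
meet $A_{d+1}$ in $V$ and have image $W$. They form an affine space of dimension
$\lambda\mu$. As $P_1W\subset V$, each of them defines an ideal $I\subset P$ of
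colength $\ell$. These are the ideals of the theorem. Let
$Z\subset\Hilb^\ell(\IA^3)$ be the closure of the set of all their translates.
We will see in Section \ref{degeneration} that $Z$ is not empty.

\begin{lemma}\label{lower}--- $Z$ is irreducible, and
$\dim Z\geq(k+1)\ell-\gamma-1$.
\end{lemma}

\prf The pairs $(f,I)$ form an irreducible variety of dimension
$$\dim(\gm^{2k}/\gm^{d+2})+\kappa(\kappa+k)+2k\lambda .$$
For fixed $I$, the element $f$ lies in $I/\gm^{d+2}$, which has codimension
$\ell-\binom{2k+2}{3}$ in $\gm^{2k}/\gm^{d+2}$. Adding the translations we find
\begin{equation}\label{count}
\dim Z\geq\kappa(\kappa+k)+2k\lambda+\ell-\binom{2k+2}{3}+3,
\end{equation}
and the right hand side equals $(k+1)\ell-\gamma-1$.\qed

\begin{lemma}\label{tangent}--- The tangent space of $\Hilb^\ell(\IA^3)$ at each
of the ideals $I$ has dimension greater than $(k+1)\ell-\gamma-1$.
\end{lemma}

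\prf Let $T=P/I$ and $h_j=\dim\gm^jT/\gm^{j+1}T$. Let $\gl=\End_\IC(T)$, and let
$\gl^n$ be the space of all $\xi\in\gl$ with $\xi(\gm^jT)\subset\gm^{j+n}T$ for
all $j$, where $\gm^j=P$ for $j\leq0$. The Koszul complex
$C^p=\gl\otimes\Lambda^p\IC^3$ of the operators $[x,\,\cdot\,]$,
$[y,\,\cdot\,]$, $[z,\,\cdot\,]$ computes $\Ext^p_P(T,T)$, and
$\Ext^1_P(T,T)=\Hom_P(I,T)$ is the tangent space. Consider the subcomplex
$D^p=\gl^{p-1}\otimes\Lambda^p\IC^3$.

If $[x,\xi],[y,\xi],[z,\xi]\in\gl^0$, then $\xi(\gm^jT)\subset\gm^{j-1}T$ by
induction on $j$, so that $\xi\in\gl^{-1}$. This says that $H^0(C/D)=0$. Hence
$h^0(D)=\ell$, and $H^1(D)$ embeds into $H^1(C)$. Since
$(\gl^n)^\perp=\gl^{1-n}$ for the trace form, the same statement says that
$D^2\to D^3$ is surjective. Using $\dim\gl^n/\gl^{n+1}=\sum_jh_jh_{j+n}$ we get
$$h^1(C)\geq\ell-\chi(D)=\ell+\sum_j(h_j-h_{j-1})^2.$$
The last values of $h$ are $2\kappa-k,\ \kappa+\lambda,\ \lambda,\ 0$, so the
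sum is at least $\kappa^2+\frac12(\kappa-k)^2$. On the other hand, the right
hand side of (\ref{count}) is less than $\ell+\kappa^2+3k\kappa+2k^2$. As
$\kappa\geq10k$, the lemma follows.\qed

\section{Quotients on a Surface}\label{surface}

Let $G$ be a free module of rank $k$ over a $\IC$-algebra, and let $T=G/K$ have
dimension $j<\infty$. Write $\Stab(K)=\{\theta\in\End(G)\mid\theta K\subset K\}$.
Since $\End(T)=\Stab(K)/\Hom(G,K)$, we have
$$c(T):=kj-\dim\End(T)=\dim\big(\End(G)/\Stab(K)\big)\geq0.$$
This number is additive over the points of the support of $T$, and it is lower
semi-continuous in families.

We first treat a smooth point. Let $R=\IC[[u,v]]$, with maximal ideal $\gm_R$.
By \cite[Lemma 2]{EL}, if $K\subset R^k$ has finite colength and the socle of
$R^k/K$ has dimension $i$, then
\begin{equation}\label{generators}
\dim K/\gm_RK=k+i.
\end{equation}
For $j\geq1$ let $S(j,i,c)$ be the locus of quotients $R^k\to T$ of length $j$
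with socle dimension $i$ and with $c(T)=c$. If it is not empty, define its
{\em defect} by
$$\Delta=kj+c-2-\dim S(j,i,c).$$

\begin{lemma}\label{smooth}--- One has $\Delta\geq1$ and
$j\leq\varphi(\Delta):=\frac38(\Delta+2)(4\Delta+9+2k^2)$.
\end{lemma}

\prf Let $K^0=K$, $K^{\nu+1}=K^\nu:\gm_R$ and $b_\nu=\dim K^{\nu+1}/K^\nu$, so
that $b_0=i$ and $\sum b_\nu=j$. Then $K^\nu$ is given by a subspace of
codimension $b_\nu$ in $K^{\nu+1}/\gm_RK^{\nu+1}$, a space of dimension
$k+b_{\nu+1}$ by (\ref{generators}). The submodules with a given sequence
$(b_\nu)$ therefore form a family of dimension at most
\begin{equation}\label{chain}
\sum_\nu b_\nu(k+b_{\nu+1}-b_\nu)
=kj-\frac{i^2}2-\frac12\sum_\nu(b_\nu-b_{\nu+1})^2\leq kj-\frac{i(i+1)}2.
\end{equation}
This shows that $c+\frac12i(i+1)\leq\Delta+2$, and hence that $\Delta\geq1$ if
$i\geq2$. If $i=1$, then $T$ is dual to a cyclic module, so $c=(k-1)j\geq2$ and
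again $\Delta\geq1$. Here the assumption $k\geq3$ is essential.

Next let $J\subset R$ be the ideal generated by the coordinates of the elements
of $K$. Then $J^{\oplus k}=\End(R^k)\cdot K\supset K$. So $J$ has colength at
most $j/k$, and by (\ref{chain}) for rank one it depends on at most $j/k$
parameters. Each of the $k+i$ generators of $K$ defines a linear map
$\End(R^k)/\Stab(K)\to J^{\oplus k}/K$, and the images of these maps span the
target. Thus $\dim J^{\oplus k}/K\leq c(k+i)$. For fixed $J$, the number of
parameters for $K$ is bounded by the dimension of the tangent space
$\Hom(K,J^{\oplus k}/K)$, which is at most $c(k+i)^2$. Altogether,
$$kj+c-2-\Delta\leq j/k+c(k+i)^2.$$
Now use $k-1/k\geq8/3$, $c\leq\Delta+2$ and
$(k+i)^2\leq2k^2+2i^2\leq2k^2+4(\Delta+2)$.\qed

\medskip
Let $q=xy-z^2$ and $\ko_Q=P/(q)$. Let $\Quot_0(n)$ be the projective variety of
quotients of $\ko_Q^k$ of length $n$ which are supported at the vertex of the
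cone $Q$.

\begin{lemma}\label{vertex}--- $\dim\Quot_0(n)\leq kn$.
\end{lemma}

\prf Identify $\ko_Q$ with the even part of $\IC[u,v]$ by
$(x,y,z)=(u^2,v^2,uv)$. Let $N$ be the variety of $\ko_Q$-module structures on
$\IC^n$ with support at the vertex. It suffices to show that $\dim N\leq n^2$.

Let $\Lambda$ be the variety of ${\mathbb Z}/2$-graded $\IC[u,v]$-module
structures on $\IC^n\oplus\IC^{n'}$ for which $u$ and $v$ are odd and nilpotent.
This is the nilpotent variety of the quiver with two vertices joined by two
edges. By \cite[Theorem 12.3]{Lusztig} its dimension is half that of the ambient
space of matrices, namely $2nn'$. The group ${\rm GL}(n')$ acts freely on the
open subset $\Lambda^\circ$ where the even part generates the module. Taking the
even part gives an invariant morphism $\Lambda^\circ\to N$, whose image
therefore has dimension at most $2nn'-n'^2\leq n^2$. Every $T\in N$ is the even
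part of $\IC[u,v]\otimes_{\ko_Q}T$, so these images for $n'\leq2n$ cover $N$.\qed

\section{An Ideal with Few Endomorphisms}\label{special}

From now on let $G=\ko_Q[t]/(t^k)$, graded by $\deg t=2$. This is a free
$\ko_Q$-module with basis $1,t,\dots,t^{k-1}$, and $\End(G)$ always means
$\End_{\ko_Q}(G)$. Since $\dim(\ko_Q)_n=2n+1$, the endomorphisms of degree at
most one form a space of dimension
$$\sum_{b=0}^{k-1}(k-b)(2b+2)^2=\gamma+4.$$
Four of these dimensions come from the scalars $\ko_Q\cdot\id$. Hence
\begin{equation}\label{gamma}
\dim\,\End(G)\big/\big(\ko_Q\cdot\id+\End(G)_{\geq2}\big)=\gamma.
\end{equation}

Let $\tau=\dim\End(G)_1$, and fix an integer
$\rho>\gamma\cdot\max_{1\leq\Delta\leq\gamma}\varphi(\Delta)/\Delta$. Both
depend only on $k$. As $\lambda+\mu=k(a+1)$, we can choose $C_k$ such that
$\lambda,\mu\geq C_k$ implies $d\geq2k$, $\kappa\geq10k$ and
\begin{equation}\label{large}
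\lambda,\mu\geq\tau\rho,\qquad 2(d-2k+2)+1\geq\tau\rho,\qquad
\kappa/2-2k\geq3\tau\rho.
\end{equation}
For $k=3$ one has $\gamma=76$ and $\tau=34$, and one may take $\rho=9682$ and
$C_3=10^6$.

\begin{lemma}\label{bilinear}--- Let $\Theta$ be a $\tau$-dimensional space of
bilinear forms on $F\times F'$, and let $\Pi\subset\Theta$ be a
three-dimensional subspace. Let $\alpha\geq\rho$ and
$\tau\rho\leq\beta\leq\dim F'-3\alpha$. Assume that the non-zero forms in
$\Theta$ have rank $\geq\tau\rho$, and that those in $\Pi$ have rank
$\geq3\alpha+3\tau\rho$. Then there are subspaces $U\subset F$ and
$U'\subset F'$ of dimension $\alpha$ and $\beta$ such that
\begin{enumerate}
\item the map $\Pi\otimes U\to F'^*$ is injective,
\item the forms in $\Pi$ vanish on $U\times U'$,
\item the forms in $\Theta\setminus\Pi$ have rank $\geq\rho$ on $U\times U'$.
\end{enumerate}
\end{lemma}

\prf Regard the forms as maps $F\to F'^*$. We use the following remark. Let
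$\Theta'\subset\Theta$, $F_1\subset F$ and $L\subset F'^*$ be subspaces, and
suppose that every non-zero $\theta\in\Theta'$ has rank at least
${\rm codim}\,F_1+\dim L+\dim\Theta'$. Then for general $e\in F_1$ the map
$\Theta'\to F'^*/L$, $\theta\mapsto\theta e$, is injective. Indeed, for each
point $[\theta]$ of the projective space of $\Theta'$, the condition
$\theta e\in L$ has codimension at least $\dim\Theta'$ in $F_1$.

Applying the remark $\rho$ times with $\Theta'=\Theta$ and $F_1=F$, we find
$U_1\subset F$ of dimension $\rho$ such that $\Theta\otimes U_1\to F'^*$ is
injective. Dually, $F'\to(\Theta\otimes U_1)^*$ is surjective. Choose
$U'_1\subset F'$ which maps isomorphically onto the subspace
$((\Theta/\Pi)\otimes U_1)^*$. Then $\dim U_1'\leq\tau\rho$, and the pair
$(U_1,U_1')$ has the three properties.

Let $F_1\supset U_1$ be the orthogonal space of $U_1'$ with respect to $\Pi$. Its
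codimension is at most $3\tau\rho$. By the remark with $\Theta'=\Pi$, we can
enlarge $U_1$ inside $F_1$, one vector at a time, to a space $U$ of dimension
$\alpha$ with property 1. Finally take any $U'$ of dimension $\beta$ with
$U_1'\subset U'\subset(\Pi U)^\perp$.\qed

\begin{proposition}\label{robust}--- There is a regular pair $(W,V)$ in $G$ such
that the ideal $K_0=W\oplus V\oplus G_{\geq d+2}$ has the following property:
every $\ko_Q$-submodule $K\subset G$ with $K_0\subset K$ and $\dim K/K_0<\rho$
satisfies $c(G/K)\geq\gamma$.
\end{proposition}

\prf Consider $\Theta=\End(G)_1$ and $\Pi=P_1\cdot\id$ as spaces of forms on
$G_d\times G_{d+1}^*$. As $\ko_Q$ is a domain, a non-zero element of $\Theta$
has rank at least $\dim(\ko_Q)_{d-2k+2}=2(d-2k+2)+1$, and a non-zero element of
$\Pi$ has rank $2\kappa+k$. Apply Lemma \ref{bilinear} with
$(F,\alpha,\beta)=(G_{d+1}^*,\lambda,\mu)$ if $2\lambda\leq\kappa$, and with
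$(F,\alpha,\beta)=(G_d,\mu,\lambda)$ otherwise. In both cases
$\alpha\leq\kappa/2+k$, so the hypotheses follow from (\ref{room}) and
(\ref{large}). We obtain a regular pair such that
\begin{equation}\label{rank}
{\rm rank}\,(\theta:W\to G_{d+1}/V)\geq\rho\quad\mbox{for all non-scalar }
\theta\in\End(G)_1.
\end{equation}
Note that $K_0$ is an ideal, because $t$ has degree two.

By (\ref{gamma}) it is enough to show that
$\Stab(K)\subset\ko_Q\cdot\id+\End(G)_{\geq2}$. Suppose that $\theta\in\Stab(K)$
is not of this form. After subtracting a scalar and multiplying by a power of
$x$ we may assume that $\theta=\theta_1+\theta'$, where $\theta_1$ is non-scalar
of degree one and $\theta'\in\End(G)_{\geq2}$. Since $\theta'W\subset K_0$, we
have $\theta_1W\subset K$. Then (\ref{rank}) gives $\dim K/K_0\geq\rho$, a
contradiction.\qed

\section{The Degeneration}\label{degeneration}

Consider the family of threefolds
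$$X_{\varepsilon,\eta}=\{(x,y,z,t)\in\IA^4\mid q=\varepsilon t+\eta\},\qquad
(\varepsilon,\eta)\in\IA^2,$$
and its relative Hilbert scheme $H\to\IA^2$ of subschemes of length $\ell$. For
$\varepsilon\neq0$ the coordinates $x,y,z$ identify $X_{\varepsilon,\eta}$ with
$\IA^3$. For $\varepsilon=0$ we get $Q_\eta\times\IA^1$, where
$Q_\eta=\{q=\eta\}$ is smooth if $\eta\neq0$, and $Q_0=Q$. Let $H'\subset H$ be
the locus $\varepsilon=0$. The ideal of Proposition \ref{robust} defines a point
$[K_0]\in H'$ over $\eta=0$.

The second parameter $\eta$ is needed to make the estimate sharp. It adds one to
the dimension of $H$, but by the next proposition it does not enlarge the bound
for $H'$.

\begin{proposition}\label{upper}--- Every irreducible component $Y$ of $H'$
through $[K_0]$ has dimension at most $(k+1)\ell-\gamma$.
\end{proposition}

\prf A point of $Y$ is a quotient algebra $T$ of $\ko_{Q_\eta}[t]$. We replace
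$Y$ by the open neighbourhood of $[K_0]$ on which $1,t,\dots,t^{k-1}$ generate
$T$ over $\ko_{Q_\eta}$. Decompose $T$, as an $\ko_{Q_\eta}$-module, according
to its support:
$$T=T_0\oplus T_1\oplus\dots\oplus T_p .$$
Here $T_0$ is supported at the vertex, and is zero if $\eta\neq0$, whereas
$T_1,\dots,T_p$ are non-zero and supported at distinct smooth points. On a dense
open subset $Y^\circ\subset Y$ the length $n_0$ of $T_0$, the number
$c_0=c(T_0)$, and the unordered collection of invariants $(j_\nu,i_\nu,c_\nu)$
of $T_1,\dots,T_p$ are constant. Let $\Delta_\nu$ be the corresponding defects.
Put $\delta=0$ if $\eta$ is constant on $Y$, and $\delta=1$ otherwise.

Let $\widetilde Y$ be the variety of points of $Y^\circ$ together with an
arbitrary surjection $\ko_{Q_\eta}^k\to T$. It has dimension $\dim Y+k\ell$, and
it maps to the relative quotient scheme of $\ko^k_{Q_\eta}$. By Lemma
\ref{vertex} and the definition of the defect, the image has dimension at most
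$$\delta+kn_0+\sum_{\nu=1}^p\big(2+\dim S(j_\nu,i_\nu,c_\nu)\big)
=\delta+k\ell+\sum_{\nu=1}^p(c_\nu-\Delta_\nu).$$
A point in the fibre over a quotient $T$ is determined by the endomorphism $t$
of $T$ and the element $1\in T$. So the fibres have dimension at most
$$\dim\End(T)+\ell=(k+1)\ell-c_0-\sum_{\nu=1}^pc_\nu.$$
Adding the two bounds gives
\begin{equation}\label{estimate}
\dim Y\leq\delta+(k+1)\ell-c_0-\sum_{\nu=1}^p\Delta_\nu.
\end{equation}

Assume that $\dim Y>(k+1)\ell-\gamma$. Then $\sum\Delta_\nu\leq\gamma$. By Lemma
\ref{smooth} and the choice of $\rho$ it follows that
$$\ell-n_0=\sum_{\nu=1}^p j_\nu\leq\sum_{\nu=1}^p\varphi(\Delta_\nu)<\rho .$$
As $\rho\leq\ell$, we get $n_0>0$. Hence $\eta$ vanishes on $Y$ and $\delta=0$,
and (\ref{estimate}) now shows that $c_0<\gamma$.

Every point $s\in Y$ thus defines a submodule $K_s\subset G$, the kernel of the
surjection given by $1,\dots,t^{k-1}$. The set
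$$\big\{(s,[G/K])\in Y\times\Quot_0(n_0)\;\big|\;K_s\subset K,\
c(G/K)<\gamma\big\}$$
is closed, and hence proper over $Y$. Its image contains $Y^\circ$, as we see by
taking $G/K=T_0$. So the image also contains $[K_0]$. This yields a submodule
$K\supset K_0$ with $\dim K/K_0=\ell-n_0<\rho$ and $c(G/K)<\gamma$, which
contradicts Proposition \ref{robust}.\qed

\medskip
{\em Proof of Theorem \ref{main}.} The graded algebras
$B_\varepsilon=P[t]/(q-\varepsilon t,\,t^k)$ are complete intersections and form
a flat family, with $B_0=G$ and $B_\varepsilon=P/(q^k)$ for $\varepsilon\neq0$.
The scheme of regular pairs is smooth over the $\varepsilon$-line. So the pair
of Proposition \ref{robust} is a limit of regular pairs in $B_\varepsilon$ with
$\varepsilon\neq0$. These define homogeneous ideals belonging to $Z$, with
$f=q^k$. In particular $Z$ is not empty, and $[K_0]$ lies in the closure of
$$Z\times\{(\varepsilon,\eta)\mid\varepsilon\neq0\}\subset
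\Hilb^\ell(\IA^3)\times\{(\varepsilon,\eta)\mid\varepsilon\neq0\}=H\setminus H'.$$

Let $Z'$ be an irreducible component of $\Hilb^\ell(\IA^3)$ containing $Z$. The
closure of $Z'\times\{\varepsilon\neq0\}$ in $H$ is irreducible of dimension
$\dim Z'+2$ and passes through $[K_0]$. By the principal ideal theorem, its
intersection with $H'$ has dimension $\dim Z'+1$ at $[K_0]$. Proposition
\ref{upper} and Lemma \ref{lower} give
$$\dim Z'\leq(k+1)\ell-\gamma-1\leq\dim Z.$$
Therefore $Z=Z'$ is an irreducible component of dimension $(k+1)\ell-\gamma-1$.
It is elementary by construction, and generically non-reduced by Lemma
\ref{tangent}.

\'Etale coordinates on an open subset of $X$ identify $\Hilb^\ell(X)$ with
$\Hilb^\ell(\IA^3)$, \'etale locally near the subschemes supported at a single
point. Hence $Z$ defines a component of $\Hilb^\ell(X)$ with the same
properties. Finally, the quotients of $E$ which are isomorphic to structure
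sheaves of subschemes form an open subset of $\Quot(E,\ell)$. This subset is
smooth over $\Hilb^\ell(X)$, with irreducible fibres of dimension $(r-1)\ell$.
The closure of the preimage of our component is the one asserted in the
theorem.\qed

\medskip
{\em Proof of Corollary \ref{many}.} Fix $k\geq3$. As $(k^3-k)/3$ is even, every
large even $\ell$ can be written uniquely as $ka(a+1)+(k^3-k)/3+2\lambda$ with
$0\leq\lambda<k(a+1)$. Up to a constant depending only on $k$, the number
$4\ell$ equals
$$k(2a+1)^2+8\lambda=k(2a+3)^2-8\mu.$$
So the theorem applies unless $4\ell$ is within a bounded distance of $kb^2$ for
some odd $b>0$. If this happens both for $k$ and for $4^mk$ with $m\geq1$, then
$|b^2-(2^mb')^2|$ is bounded for some odd $b,b'>0$. But this number is at least
$b$, so $\ell$ is bounded. Thus, given $n$, for all large even $\ell$ the
theorem applies to at least $n$ of the values $k=3\cdot4^m$, $0\leq m\leq n$.
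For large $\ell$ the resulting components have different dimensions.\qed

\end{document}
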